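\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
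\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Moments of Artin--Schreier $L$-functions]{All moments of Artin--Schreier $L$-functions in the polynomial family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove asymptotic formulas with power-saving error for all shifted moments of the $L$-functions of the curves $y^p-y=f(x)$. Here $f$ runs over polynomials of growing degree over a fixed, sufficiently large finite field of odd characteristic $p$.
\end{abstract}
\maketitle

\section{Introduction}

In this article we determine all moments in the polynomial family of Artin--Schreier $L$-functions over a fixed large finite field. Let $p$ be an odd prime, $q$ a power of $p$, and $\psi$ a nontrivial character of $\F_p$. For $f\in\F_q[x]$ of degree $d\ge2$ prime to $p$, put
\[
L(u,f)=\sum_{A\text{ monic}}\psi\Big(\tr_{\F_q/\F_p}\sum_{A(\alpha)=0}f(\alpha)\Big)u^{\deg A},
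\]
roots being counted with multiplicity. This is a polynomial of degree $N:=d-1$. The product of the $L(u,cf)$, $c\in\F_p^\times$, is the numerator of the zeta function of $y^p-y=f(x)$.

Write $\langle\,\cdot\,\rangle$ for the mean over all $f$ of degree $d$. For fixed $q$ and $d\to\infty$, Florea, Jones and Lal\'in \cite{FJL} evaluated the second absolute moment exactly, obtaining in particular
\begin{equation}\label{eq:second}
\big\langle|L(q^{-1/2},f)|^2\big\rangle=\frac{1-q^{1-p}}{(1-q^{1-p/2})^2}\,d+O(1).
\end{equation}
They also found the limit of $\langle L(q^{-1/2},f)^k\rangle$, without absolute value, when $(k+1)(\log_q(k+2)+\frac1{2p})<\frac12$. This condition forces $k<p-1$. Their family omits the monomials $x^{ip}$, $i>0$, which does not affect the means. The zeros in this family were studied by Entin \cite{Ent} and Entin--Pirani \cite{EP}. We know of no earlier asymptotic formula for an absolute moment beyond the second, for any fixed $q$.

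The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicts all moments. For quadratic characters and large odd $q$, the prediction was proved in \cite{BDPW,MPPRW} through the homology of braid groups, a method that depends on tame ramification. For the wildly ramified family of all characters ramified only at infinity, Sawin \cite{Saw} reduced the prediction to a hypothesis on the vanishing of cohomology. We prove a vanishing theorem of that kind for the Artin--Schreier family.

To state the result, let $\cF_{d,a}$ be the set of $f\in\F_q[x]$ with leading term $ax^d$ and $f(0)=0$. Put $\Lambda(z,f)=L(z/\sqrt q,f)$ and let $\varepsilon(f)$ be its leading coefficient. Then $|\varepsilon(f)|=1$ and
\begin{equation}\label{eq:fe}
\Lambda(z,f)=\varepsilon(f)z^N\Lambda(1/z,-f).
\end{equation}
For $\mathbf c\in(\F_p^\times)^r$ and $\mathbf z=(z_1,\dots,z_r)$, define
\[
D(\mathbf z;\mathbf c)=\prod_i\Big(1-\frac{z_i}{\sqrt q}\Big)^{-1}\prod_{P\ne x}\frac1p\sum_{\xi^p=1}\prod_i\Big(1-\xi^{c_i}\Big(\frac{z_i}{\sqrt q}\Big)^{\deg P}\Big)^{-1},
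\]
where $P$ runs over monic irreducible polynomials. Expanding the Euler factors to second order shows that
\begin{equation}\label{eq:D0}
D_0(\mathbf z;\mathbf c):=D(\mathbf z;\mathbf c)\prod_{i<l,\ c_i+c_l=0}(1-z_iz_l)
\end{equation}
is holomorphic for $|z_i|<q^{1/6}$. For $S\subset\{1,\dots,r\}$, let $(\mathbf z^S;\mathbf c^S)$ be obtained by replacing $(z_i,c_i)$ with $(1/z_i,-c_i)$ for $i\in S$. Put $z_S=\prod_{i\in S}z_i$ and $\varepsilon_S=\prod_{i\in S}\varepsilon(c_iax^d)$.

\begin{thm}[Theorem \ref{thm:moments}]\label{thm:main}
There are $q_0,\delta>0$, depending only on $p$ and $r$, with the following property. If $q\ge q_0$, $p\nmid d$, $a\in\F_q^\times$ and $|z_i|=1$, then
\[
\frac1{|\cF_{d,a}|}\sum_{f\in\cF_{d,a}}\prod_{i=1}^r\Lambda(z_i,c_if)
=\sum_{S:\ \sum_{i\in S}c_i=0}\varepsilon_Sz_S^ND(\mathbf z^S;\mathbf c^S)+O_{q,r}(q^{-\delta d}).
\]
The poles of the terms on the right cancel in the sum.
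\end{thm}

The condition on $S$ is an equality in $\F_p$. Thus the moment $\langle L(q^{-1/2},f)^k\rangle$ acquires further main terms once $k\ge p$. For absolute moments we get the following extension of \eqref{eq:second}. Put $\cC=\{1,\dots,(p-1)/2\}$ and $|P|=q^{\deg P}$.

\begin{cor}\label{cor:absolute}
Let $k_c$, $c\in\cC$, be nonnegative integers with $K:=\sum k_c^2>0$. If $q$ is large in terms of $p$ and $K$, then
\[
\Big\langle\prod_{c\in\cC}|L(q^{-1/2},cf)|^{2k_c}\Big\rangle
=\mathfrak a\,d^K\prod_{c\in\cC}\prod_{i=0}^{k_c-1}\frac{i!}{(i+k_c)!}+O(d^{K-1}),
\]
where
\[
\mathfrak a=\prod_P\Big(1-\frac1{|P|}\Big)^K\frac1p\sum_{\xi^p=1}\prod_{c\in\cC}\big|1-\xi^c|P|^{-1/2}\big|^{-2k_c}.
\]
\end{cor}

One nonzero $k_c$ gives every even moment of $|L(q^{-1/2},f)|$. Equal $k_c$ give every integral moment of the central value of the numerator of the zeta function.

The proof runs as follows. As in \cite{Saw}, we expand the moment in Schur functions. Short ones are evaluated by orthogonality. For the others we prove that the associated local system has no cohomology in a linear range of low degrees (Theorem \ref{thm:vanishing}). To do so, we restrict to the linear space of polynomials $xh(x)^Q$ at infinity of the parameter space, where $Q$ is a power of $p$. Their derivative is $h^Q$, so their critical points move freely. A change of uniformizer at each critical point splits the nearby cycles into local factors. The degree-zero parts of these factors are governed by coordinate rings of Grassmannians. Everything else costs cohomological degree in proportion to the number of critical points involved. The idea of comparing with the degree-zero part is related to the argument of \cite{MPPRW}, and the sheaves of Section \ref{sec:invariants} are of the kind attached to commutative factorization algebras in \cite{BD}.

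We fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\mathbb C$. Sheaves are $\Ql$-sheaves; results cited for finite coefficients are applied to lattices and passed to the limit. Cohomology is taken over an algebraic closure $\F$ of $\F_p$. We omit Tate twists in geometric arguments and identify universally homeomorphic schemes. We write $\cL(g)$ for the Artin--Schreier sheaf of a function $g$. A \emph{Kummer sheaf} is a lisse sheaf of rank one and of finite order prime to $p$. Finally, $Q$ is the least power of $p$ with $Q\ge7$.

\section{Determinants and monodromy groups}

Consider a family of polynomials $f$ of degree $e$ prime to $p$. For $c\in\F_p^\times$, let $V_c$ be the lisse sheaf on the parameter space with stalks $H^1_c(\mathbb A^1,\cL(cf))$. It has rank $e-1$, is pure of weight one and is dual to $V_{-c}(1)$. Moreover $L(u,cf)=\det(1-u\,\mathrm{Frob}_f\mid V_c)$; see \cite[\S3.7]{Del80}.

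\begin{lem}\label{lem:det}
On the affine space of polynomials with leading term $ax^e$, we have geometrically $(\det V_1)^p\cong\Ql$ and $\det V_c\cong(\det V_1)^c$. For $f\in\cF_{e,a}$ there is a $p$-th root of unity $\zeta(f)$ such that $\varepsilon(cf)=\varepsilon(cax^e)\zeta(f)^c$ for all $c$.
\end{lem}

\begin{proof}
Twist $\det V_1$ by a constant so that it is trivial at $ax^e$. The result has finite order \cite[1.3.4]{Del80}. Its traces lie in the $p$-th cyclotomic field, so the order divides $2p$. Affine space over $\F$ has no connected \'etale double cover, so the order divides $p$. Let $\zeta$ be the trace function. The automorphism $\xi\mapsto\xi^c$ of the cyclotomic field gives the formula for $\varepsilon(cf)$, over every finite extension of $\F_q$. Chebotarev's theorem gives the isomorphism.
\end{proof}

\begin{lem}\label{lem:monodromy}
Let $\mu$ be a positive multiple of $Q$ and let $Y(\mu)$ be the space of polynomials $z^{\mu+1}+b_{\mu-1}z^{\mu-1}+\dots+b_0$. The geometric monodromy group of $\bigoplus_{c\in\cC}V_c$ on $Y(\mu)$ is
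\[
\{(g_c)\in\GL_\mu^{\cC}\mid\text{there is $\xi$ with $\xi^p=1$ and $\det g_c=\xi^c$ for all $c$}\}.
\]
\end{lem}

\begin{proof}
For $p$ odd and $e\ge8$ prime to $p$, the geometric monodromy group of $V_c$ on the space of all polynomials of degree $e$ contains $\SL_{e-1}$ \cite[Theorem 3.9.2]{Kat05}. Affine substitutions in $z$ do not change $V_c$, so the same holds on $Y(\mu)$.

Let $c\ne c'$ be in $\cC$. Over any $\F_q$, the mean of $|\tr V_c|^2|\tr V_{c'}|^2$ over monic polynomials of degree $\mu+1$ is $q^2$. Indeed, by orthogonality and Vandermonde's determinant, it counts the quadruples for which the divisor $c([x_1]-[y_1])+c'([x_2]-[y_2])$ vanishes modulo $p$. This forces $x_1=y_1$ and $x_2=y_2$. Hence the geometric invariants of $\End V_c\otimes\End V_{c'}$ are one-dimensional. So $V_{c'}$ is not a rank-one twist of $V_c$ or of its dual. By the Goursat--Kolchin--Ribet criterion \cite[1.8.2]{Kat90}, the group contains $\SL_\mu^{\cC}$.

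By Lemma \ref{lem:det} it remains to show that $\det V_1$ is nontrivial. The polynomial $z^{\mu+1}+z^2$ has $\mu$ distinct critical points. By interpolation, the critical values are \'etale coordinates on $Y(\mu)$ near it. So some $P$ has simple critical points whose critical values have a nonzero sum $\sigma$. By stationary phase \cite[\S\S2.3--2.5]{Lau}, the sheaf $\det V_1$ of the family $\lambda P$ is $\cL(\lambda\sigma)$ times a tame character at $\lambda=\infty$. After adjoining $\lambda^{1/(\mu+1)}$ and rescaling $z$, this family maps to $Y(\mu)$.
\end{proof}

Fix vector spaces $E_c=\Ql^{r_c}$ for $c\in\cC$ and put $G_E=\prod_c\GL(E_c)$. For a highest weight $\nu=(\nu^c)_c$ with nonnegative entries, let $E_\nu$ be the irreducible representation of $G_E$. Let $V_\nu$ be the tensor product of the Schur functors of the $V_c$ whose diagrams have column lengths $\nu^c$. Skew Howe duality gives
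\begin{equation}\label{eq:howe}
\cW:=\bigwedge\Big(\bigoplus_{c\in\cC}V_c\otimes E_c\Big)=\bigoplus_\nu V_\nu\otimes E_\nu,
\end{equation}
where the entries of $\nu$ lie between $0$ and the rank of $V_c$.

\begin{defn}
A \emph{colour} is a tuple $j=(j_c)$ with $0\le j_c\le r_c$ and $\sum cj_c\equiv0\pmod p$. Let $J$ be the set of colours. Let $\omega_j$ be the weight whose $c$-th component consists of $j_c$ ones followed by zeros. If the entries of $\nu$ lie in $[0,M]$, its \emph{defect} is
\[
\df_M(\nu)=\min_{j\in J}\|\nu-M\omega_j\|_\infty.
\]
\end{defn}

Suppose that $\nu'$ and $\nu''$ have entries in $[0,M']$ and $[0,M'']$, and that $E_\nu$ occurs in $E_{\nu'}\otimes E_{\nu''}$. Then $\nu-\nu'$ is a weight of $E_{\nu''}$, so its entries lie in $[0,M'']$. Hence
\begin{equation}\label{eq:subadd}
\df_{M'+M''}(\nu)\le\df_{M'}(\nu')+M''.
\end{equation}

\section{Changes of uniformizer}

We need a version of the classical polynomial normal form for unfoldings which holds along a whole closed subscheme of the base.

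\begin{lem}\label{lem:normal}
Let $(A,I)$ be a noetherian henselian pair over $\F$ and let $R$ be the henselization of $A[t]$ along $(I,t)$. Let $w$ and $\mu\ge0$ be integers with $p\nmid w+\mu$. Let $P\in A[t]$ satisfy $P\equiv t^\mu u(t)\pmod I$, where $u(0)=\gamma^{w+\mu}$ and $\gamma\in(A/I)^\times$. Then there are unique $b_0,\dots,b_{\mu-1}\in I$ and $\eta\in R$ with $\eta\equiv\gamma\pmod{(I,t)}$ such that $z=t\eta$ satisfies
\[
t^wP(t)=z^w(z^\mu+b_{\mu-1}z^{\mu-1}+\dots+b_0).
\]
\end{lem}

\begin{proof}
Put $b_\mu=1$ and $\Theta(\eta,b)=\sum_ib_it^i\eta^{w+i}$. We must solve $\Theta=P$. Modulo $I$ this reads $\eta^{w+\mu}=u$, which has a unique solution $\eta_0$ lifting $\gamma$. The linearization there is
\begin{equation}\label{eq:linear}
(\dot\eta,\dot b)\longmapsto(w+\mu)\eta_0^{w+\mu-1}t^\mu\dot\eta+\sum_{i<\mu}\dot b_it^i\eta_0^{w+i}.
\end{equation}
With respect to powers of $t$ it is triangular, with units on the diagonal. Uniqueness follows by induction on the powers of $I$.

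By Hensel's lemma, $wP+tP'$ is a unit of $R$ times a monic $\Phi\in A[t]$ with $\Phi\equiv t^\mu\pmod I$. Choose $\eta_1\in A[t]$ lifting $\eta_0$ modulo $t^{2\mu+1}$. The congruence
\[
\Theta\Big(\eta_1+\sum_{i=0}^\mu e_it^i,\,b\Big)\equiv P\pmod{t\Phi^2}
\]
consists of $2\mu+1$ equations over $A$ in the $2\mu+1$ unknowns $e_i,b_i$. Its Jacobian is invertible modulo $I$ by \eqref{eq:linear}, so it has a solution in $I$. Let $\eta_2$ be the resulting polynomial and put $\Theta_\eta=(\partial\Theta/\partial\eta)(\eta_2,b)$. Applying $w+t\,d/dt$ to the congruence gives
\[
\Theta_\eta\cdot(\eta_2+t\eta_2')\equiv wP+tP'\pmod{t\Phi}.
\]
Thus $\Theta_\eta$ is a unit times $\Phi$, and $P-\Theta(\eta_2,b)\in t\Theta_\eta^2R$. Newton's lemma in $R$ now gives an exact solution $\eta\equiv\eta_2\pmod{t\Theta_\eta}$.
\end{proof}

\section{The space of polynomials $xh^Q$}

Let $Y$ be the affine space over $\F$ of polynomials
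\[
F=sx^d+a_Nx^N+\dots+a_1x.
\]
The open set $T=\{s\ne0\}$ of $\PP(Y)=\PP^N$ is the space of monic polynomials $F/s$ without constant term. It carries the sheaves $V_c$ and $\cW$, which we pull back to $\{s\ne0\}\subset Y$. Put $n=\lfloor(N-1)/Q\rfloor$ and
\[
L=\{xh^Q\mid\deg h\le n\}\subset\{s=0\}.
\]
This is a linear subspace, and $h$ is a coordinate on it up to a universal homeomorphism. Let $\Psi$ denote nearby cycles for the function $s$. Put $L^\times=L\setminus\{0\}$ and $\cA=\Psi(\cW)|_{L^\times}$.

\begin{lem}\label{lem:lefschetz}
We have $\cA\in{}^pD^{\ge n+1}(L^\times)$. If $H^i(T,V_\nu)\ne0$ with $i\le n$, then $E_\nu$ occurs in $H^{i'}(L^\times,\cA)$ for some $i'\le i$.
\end{lem}

\begin{proof}
The complex $\Psi(\cW)[N]$ is perverse \cite[\S4]{Ill}. The space $L$ is cut out in $\{s=0\}$ by $N-n-1$ equations, and each lowers the perverse degree by at most one. This proves the first assertion.

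Let $u\colon T\to\PP^N$ be the inclusion. The complex $Ru_*V_\nu[N]$ is perverse, and the complement of $\PP(L)$ is a union of $N-n$ affine open sets. By Artin vanishing \cite[\S4.1]{BBD}, the compactly supported cohomology of $Ru_*V_\nu$ on this complement vanishes in degrees at most $n$. So $H^i(T,V_\nu)$ injects into $H^i(\PP(L),Ru_*V_\nu)$. The lowest nonzero cohomology group on $\PP(L)$ injects into that on the $\mathbb G_m$-torsor $L^\times$. There the complex is the derived inertia invariants of $\Psi(V_\nu)$. The Hochschild--Serre spectral sequence and \eqref{eq:howe} finish the proof.
\end{proof}

We next recall stationary phase in families. Extend $\cL(cF/s)$ by zero to $\PP^1\times Y$. It is universally locally acyclic over $Y$ outside $\{x=\infty\}\cup\{F'(x)=0\}$; to see this, use $F$ as a coordinate and apply \cite[1.3.1.2]{Lau}. Let $y=xh^Q$ be a geometric point of $L^\times$. Near $y$ the exceptional set is finite over $Y$, and the sheaf vanishes on the fibre over $y$. Under this finiteness condition, vanishing cycles over a general base are constructible and commute with base change \cite[Proposition 6.1]{Org}, \cite[Proposition 2.8]{Sai}. By proper base change, restriction therefore gives an isomorphism
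\begin{equation}\label{eq:phase}
V_c=\bigoplus_vV_{c,v}
\end{equation}
on the part $s\ne0$ of the strict henselization of $Y$ at $y$. Here $V_{c,v}[-1]$ is the direct image from the strict henselization of $\PP^1\times Y$ at $(v,y)$. It vanishes unless $v=\infty$ or $h(v)=0$. Restriction maps are transitive, so at a generization of $y$ in $L$, the sheaf $V_{c,v}$ is the sum of the $V_{c,v'}$ with $v'$ specializing to $v$.

\begin{defn}
A \emph{slice} $Z$ is given by a finite set $\Sigma\subset\PP^1(\F)$ containing $0$ and $\infty$, a nonzero polynomial $h_0$ with zeros in $\Sigma$, and an integer $0\le n_Z\le n-\deg h_0$. It is the subvariety
\[
Z=\{h=h_0g\mid g\text{ monic of degree $n_Z$ with no zero in }\Sigma\}\cong\Sym^{n_Z}(\PP^1\setminus\Sigma)
\]
of $L^\times$. Let $L_Z$ be the henselization of $L$ along $Z$. Put $d_0=1+Q\deg h$, $\mu_\infty=d-d_0$, and $\mu_v=Q\operatorname{ord}_vh_0$ for finite $v\in\Sigma$.
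\end{defn}

To $v\in\Sigma$ we attach a \emph{model} $Y_v$. It is the space of coefficients $b_i$ of
\[
P_v(z)=\begin{cases}
z^{\mu_v+1}+b_{\mu_v-1}z^{\mu_v-1}+\dots+b_0&(v\ne0,\infty),\\
z^{\mu_v+1}+b_{\mu_v}z^{\mu_v}+\dots+b_1z&(v=0),\\
sz^d+b_{d-1}z^{d-1}+\dots+b_{d_0}z^{d_0}&(v=\infty).
\end{cases}
\]
At its \emph{base point} all $b_i$ vanish, except that for $v=\infty$ we let $b_{d_0}$ be the leading coefficient of $h_0^Q$. Let $L_v\subset Y_v$ be the linear subspace on which $P_v|_{s=0}\in z\F[z^Q]$.

The family $P_v/s$ has a decomposition \eqref{eq:phase} at the base point. Take its summand at $z=0$ if $v$ is finite, and at $z=\infty$ otherwise. Form the exterior algebra \eqref{eq:howe} of these summands, take nearby cycles, and restrict to $L_v$. This gives a complex $\cB_v$ on the henselization of $L_v$. For finite $v$ the chosen summand is all of $V_c$, because the local Fourier transform from $\infty$ to $\infty'$ of a tame sheaf vanishes \cite[2.4.3]{Lau}.

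\begin{prop}\label{prop:charts}
Let $Z$ be a slice.
\begin{enumerate}
\item On $L_Z$ there is a canonical decomposition $\cA=\bigotimes_{v\in\Sigma}\cA_v\otimes\cA_Z$. The factor $\cA_v$ is formed from the $V_{c,v}$, which have rank $\mu_v$. The factor $\cA_Z$ is formed from the remaining summands, of total rank $Qn_Z$.
\item After an abelian \'etale cover of exponent dividing $\prod_{v\ne\infty}(\mu_v+1)$, there are morphisms $\beta_v\colon L_Z\to L_v$ with $\cA_v\cong\beta_v^*\cB_v$. The same holds for any tensor construction in place of the exterior algebra. These isomorphisms respect \eqref{eq:phase} and the multiplicities of the zeros of $h$.
\item The morphism $(\beta_v)_{v\in\Sigma}$ is a limit of smooth morphisms, and $Z$ is the inverse image of the base points. If $n_Z=0$, it identifies $L_Z$ with the henselization of $\prod_vL_v$. The $\beta_v$ are compatible with passing to a smaller slice.
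\end{enumerate}
\end{prop}

\begin{proof}
\textbf{The factors.} Let $Y^+$ be the space of triples $(\tau,F,h)$ with $F\in Y$, $\tau^Q=s$ and $\deg h\le n$. Up to a universal homeomorphism it is smooth over $Y$. We embed $L$ by $h\mapsto(0,xh^Q,h)$ and compute $\cA$ on $Y^+$. Let $\operatorname{Spec}A$ be the henselization of $Y^+$ along $Z$.

For $v\in\Sigma$, the projectors in \eqref{eq:phase} are compatible with generization along $Z$. Sections of an \'etale sheaf over $Z$ extend uniquely to $\operatorname{Spec}A$. Applied to the direct image of $\End V_c$, this shows that the $V_{c,v}$ are summands of $V_c$ on $\operatorname{Spec}A[1/\tau]$. We thus obtain $\cA_v$ and $\cA_Z$, and a cup product map from their tensor product to $\cA$.

\textbf{The morphisms.} Put $F_\infty=F$. For finite $v$, put
\[
F_v=F-vh^Q+\tau^{Q-1}v^{1/Q}h.
\]
Then $(F-F_v)/s=\varphi^Q-\varphi$ with $\varphi=v^{1/Q}h/\tau$. Hence $\cL(cF/s)\cong\cL(cF_v/s)$. On $L$ we have $F_v=(x-v)h^Q$.

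Pass to the cover on which $g(v)$ has a $(\mu_v+1)$-th root for every finite $v\in\Sigma$. For finite $v$, apply Lemma \ref{lem:normal} to $F_v-F_v(v)$ with $t=x-v$ and $w=1$. If $v\ne0$, also translate $z$ to remove the term $z^{\mu_v}$. For $v=\infty$, apply the lemma to $F$ with $t=1/x$ and $w=-d$. Rescale the new coordinate to be $t+O(t^2)$, and call its inverse $z$.

In each case $F_v=P_v(z)$ for a morphism $\operatorname{Spec}A\to Y_v$ contracting $Z$ to the base point. By locality and base change in \eqref{eq:phase}, $V_{c,v}$ is the pullback of the chosen summand of the model. These isomorphisms extend from $Z$ in the same way as the projectors.

On $L$, the function $F_v$ is a polynomial in the linear coordinates of $L$. By uniqueness in Lemma \ref{lem:normal}, the restricted morphism $\beta_v$ is defined in these coordinates, and is compatible with smaller slices. The monic polynomial of that lemma has as roots the $z$-coordinates of the nearby zeros of $P$, with their multiplicities. On $L$ these zeros form $Q$ times a divisor, apart from the fixed zero of order $d-1-nQ$ at $t=0$ when $v=\infty$. So $\beta_v$ lands in $L_v$ and preserves multiplicities. No translation is needed on $L$, so the inverse image of the base points is $Z$.

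\textbf{Tangent maps.} Let $n_Z=0$, so that $Z$ is a point $xh_0^Q$. Keep $\tau=0$ and $h=h_0$ fixed, and let $\dot F$ be a tangent vector killed by all the maps to the $Y_v$. Near each $v$, it is the derivative of $xh_0^Q$ along a local vector field. This field vanishes at $v$ if $v=0$, and vanishes doubly if $v=\infty$. Hence $\dot F$ is divisible by $xh_0^Q$ and has degree less than $d_0$. So $\dot F=0$. Since $\sum\mu_v=N$, the map from $Y^+$ to $\mathbb A^1_\tau\times\prod Y_v$ is smooth at our point.

Similarly, let $\dot F=x\gamma(x^Q)$ be tangent to $L$ and killed by all $\beta_v$. Then $(x-v)\gamma(x^Q)$ is divisible by $(x-v)^{\mu_v}$ for finite $v$. The orders of vanishing of $\gamma(x^Q)$ are multiples of $Q$, so $h_0^Q$ divides it. The condition at infinity again gives $\dot F=0$. Since $\sum\dim L_v=n+1$, the map to $\prod L_v$ is \'etale.

Any closed point of a general slice is a slice with $n_Z=0$, after enlarging $\Sigma$. So (3) holds. Smooth base change and Gabber's K\"unneth formula for nearby cycles \cite[4.7]{Ill} give (1) and (2).
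\end{proof}

The stalk of $\cH^*(\cA_Z)$ at a divisor $\sum m_v[v]\in Z$ is therefore the graded tensor product of the stalks of the $\cH^*(\cA_v)$. In a multihomogeneous component, call $v$ \emph{active} if its factor has positive degree. Let $\mathrm{Fil}_e$ be the sum of the components whose active points have total multiplicity at most $e$. Under generization, a factor of degree zero maps to a product of factors of degree zero. So $\mathrm{Fil}_e$ is a subsheaf, and
\begin{equation}\label{eq:gr}
\gr_e\cH^k(\cA_Z)=\pi_!\cG_{e,k}.
\end{equation}
Here $\pi$ is the \'etale addition map from the space of pairs of disjoint divisors $(D_1,D_2)$ with $\deg D_1=e$. The stalk of $\cG_{e,k}$ is the sum of the components of degree $k$ whose active set is the support of $D_1$.

The same definition filters $\cH^*(\cA_v)$ for $v\ne0,\infty$. By Proposition \ref{prop:charts}(2), that filtration is pulled back from the model.

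\begin{cor}\label{cor:costalk}
Let $X$ be $L^\times$ or a slice, and let $\iota\colon Z\to X$ be the inclusion of a slice. Let $\Sigma'$ be the set of points added to $\Sigma$ in passing from $X$ to $Z$; for $X=L^\times$ this is all of $\Sigma$. For $v\in\Sigma'$, let $\cG_v$ be $\cA_v$, $\cH^0(\cA_v)$ or $\gr_e\cH^k(\cA_v)$. Let $\cG$ be $\cA_Z$ or $\cH^0(\cA_Z)$. Then
\[
\iota^!\Big(\bigotimes_v\cG_v\otimes\cG\Big)\cong\cK\otimes\cG|_Z,\qquad\cK:=\iota^!\Big(\bigotimes_v\cG_v\Big).
\]
Each cohomology sheaf of $\cK$ is a direct sum of sheaves $\cM\otimes E_\nu$, with $\cM$ Kummer and with the entries of $\nu$ in $[0,\sum_{v\in\Sigma'}\mu_v]$.
\end{cor}

\begin{proof}
Near a closed point of $Z$, Proposition \ref{prop:charts} writes $X$ as a product of two factors, $Z$ as a point times the second factor, and the complex as an external product. So the natural map from right to left is an isomorphism. By smooth base change, $\cK$ becomes constant on an abelian cover of degree prime to $p$. The bound on $\nu$ follows from \eqref{eq:howe}.
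\end{proof}

\section{The sheaf of local invariants}\label{sec:invariants}

Fix a slice $Z$. Put $C=\PP^1\setminus\Sigma$ and $\cH_Z=\cH^0(\cA_Z)|_Z$. For a colour $j$, put $R_{j,m}=E_{mQ\omega_j}$ and choose highest weight vectors $\xi_{j,m}$. The equivariant maps sending $\xi_{j,m+m'}$ to $\xi_{j,m}\otimes\xi_{j,m'}$ make $R_j=\bigoplus_mR_{j,m}$ a graded cocommutative coalgebra.

Any such coalgebra defines a sheaf on each $\Sym^bC$. For $R_j$, the sheaf $\cR_{j,b}$ has stalk $\bigotimes_vR_{j,m_v}$ at $\sum m_v[v]$, and its generization maps are comultiplications. It is constructed on $C^b$, where it is constant on the diagonal strata. It descends because stabilizers act trivially on stalks.

\begin{lem}\label{lem:colours}
We have
\[
\cH_Z\cong\bigoplus_{\sum n_j=n_Z}\pi_!\Big(\cD\otimes\mathop{\boxtimes}_{j\in J}\cR_{j,n_j}\Big).
\]
Here $\pi$ is the addition map from the space of pairwise disjoint divisors $(D_j)$ on $C$ of degrees $n_j$, and $\cD$ is a Kummer sheaf on that space.
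\end{lem}

\begin{proof}
\textbf{Stalks.} Let $v\in C$ be a zero of order $m$ and put $\mu=mQ$. The stalk of $\cH^0(\cA_v)$ consists of the invariants of the fundamental group of the geometric Milnor fibre of the model. Write $s=\sigma^{\mu+1}$. Substituting $\sigma z$ for $z$ shows that the sheaves $V_c$ of the model are pulled back from $Y(\mu)$ by $b_i'=\sigma^{i-\mu-1}b_i$.

For any finite extension $\F((\sigma'))$ of $\F((\sigma))$, the formula $b_i=\sigma^{\mu+1-i}b_i'$ maps the spectrum of $\mathcal O(Y(\mu))[[\sigma']][1/\sigma']$ to the Milnor fibre over that field. A connected finite \'etale cover $W$ of $Y(\mu)$ pulls back to the spectrum of the domain $\mathcal O(W)[[\sigma']][1/\sigma']$. Thus the fundamental group of the geometric Milnor fibre surjects onto that of $Y(\mu)$.

By Lemma \ref{lem:monodromy} and \eqref{eq:howe}, the stalk is $\bigoplus_{j\in J}R_{j,m}$. The highest weight line of the $j$-th summand is
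\[
\ell_{v,j}=\bigwedge\nolimits^{\mathrm{top}}\Big(\bigoplus_cV_{c,v}\otimes\Ql^{j_c}\Big).
\]

\textbf{The isomorphism.} A point $(D_j)$ assigns a colour $j(v)$ to each zero. The lines $\bigwedge_v\ell_{v,j(v)}$ form a lisse sheaf $\cD$, since they are constant on Milnor fibres. There is a unique map from $\cD\otimes\bigotimes_vR_{j(v),m_v}$ to the stalk of $\cH_Z$ which is equivariant for $\prod_vG_E$ and sends $\lambda\otimes\bigotimes_v\xi_{j(v),m_v}$ to $\lambda$. These maps commute with generization, as one checks on highest weight vectors. Their sum is an isomorphism on stalks.

\textbf{The order of $\cD$.} Pull back to the space of distinct ordered points $(x_1,\dots,x_{n_Z})$ of $C$. There $\cD$ is a tensor product of sheaves $\ell_{x_a,j}$. A line on which only $x_a$ varies is a slice. By Proposition \ref{prop:charts}(2), the sheaves $\ell_{x_b,j}$ for $b\ne a$, and $\bigotimes_{v\in\Sigma}\ell_{v,j}$, have order dividing a fixed integer $M$ prime to $p$ on this line. By Lemma \ref{lem:det}, the product of the $\ell_{v,j}$ over all points $v$ is constant. So $\ell_{x_a,j}$ also has order dividing $M$ on the line.

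A rank-one sheaf which is trivial on all coordinate lines is trivial, since it descends generically along each coordinate projection in turn. Characters of symmetric groups have order at most two. Hence $\cD^{2M}$ is trivial.
\end{proof}

\begin{prop}\label{prop:uncut}
The complex $\cH_Z[n_Z]$ is perverse. If $\cM$ is a Kummer sheaf on $Z$ and $E_\nu$ occurs in $H^i(Z,\cH_Z\otimes\cM)$, then $\df_{Qn_Z}(\nu)\le Q|J|i$.
\end{prop}

\begin{proof}
The graded dual of $R_j$ is the section ring of an ample line bundle on a product of Grassmannians, possibly a point. It is Koszul \cite{IM}. Take its minimal free graded-commutative differential graded resolution. The bar construction identifies $\operatorname{Tor}(\Ql,\Ql)$ with the graded symmetric algebra on the shifted generators. So Koszulness places the generators of weight $m$ in homological degree $m-1$.

Dualize this resolution and form the associated sheaves on $\Sym^{n_j}C$. We get a complex quasi-isomorphic to $\cR_{j,n_j}$. Its term of degree $n_j-b$ is a summand of a sum of sheaves $\phi_*\Ql$, where
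\[
\phi\colon C^b\to\Sym^{n_j}C,\qquad(x_i)\mapsto\sum m_i[x_i],\qquad m_i\ge1.
\]
By Lemma \ref{lem:colours}, $\cH_Z\otimes\cM$ is therefore an iterated extension of summands of sums of complexes
\begin{equation}\label{eq:pieces}
\phi_*u_!\cM'[b-n_Z].
\end{equation}
Here the coordinates of $C^b$ are coloured, $u$ is the inclusion of the open set where coordinates of different colours are distinct, and $\cM'$ is Kummer. As $\phi$ is finite and $u$ is affine, the first assertion follows.

Choose $y\in C$ and filter by the multiplicity $m$ at $y$. The stratum is a slice $Z_m=\Sym^{n'}(C\setminus\{y\})$, where $n'=n_Z-m$. On it, $\cH_Z\otimes\cM$ is a sum of sheaves $R_{j,m}\otimes\cH_{Z_m}\otimes\cM'$ with $\cM'$ Kummer. The graded piece is the extension by zero to the closure $\Sym^{n'}C$. By \eqref{eq:subadd}, all representations in it have defect at most $Qn'$. It suffices to show that its cohomology vanishes below degree $n'/|J|$.

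Apply \eqref{eq:pieces} to $Z_m$. We are reduced to showing that $H^a(C^b,u_!\cM')=0$ for $a<b/|J|$, where $u$ now also removes the hyperplanes $x_i=y$. The sheaf $\cM'$ is a tensor product of Kummer sheaves of the linear forms defining the removed hyperplanes of $\mathbb A^b$.

Some colour has $b'\ge b/|J|$ coordinates. Let $\varpi\colon C^b\to C^{b-b'}$ forget them, and compactify them in $\PP^1$. The coordinates of other colours, and $y$, stay away from $\Sigma$. So near a boundary point, up to a lisse factor, the sheaf is an external product of Kummer sheaves in the coordinates lying in $\Sigma$ with a sheaf in the others. By the K\"unneth formula and proper base change, $R\varpi_*u_!\cM'$ commutes with base change.

Its nonzero stalks are tensor products of $b'$ complexes $R\Gamma(C,\cG)$. Each $\cG$ is the extension by zero of a lisse sheaf from an open set missing $y$, so $H^0(C,\cG)=0$. The stalks thus lie in degrees at least $b'$, as required.
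\end{proof}

\section{Vanishing of cohomology}

Put $\kappa=Q\max(|J|,9)$. For a slice $Z$, let $U_Z\subset Z$ be the open set where all zeros of $g$ have multiplicity at most three.

\begin{lem}\label{lem:devissage}
Let $W$ be a variety with a finite filtration by closed subsets, with strata $W_\alpha$, and let $W_\alpha\to B_\alpha$ be morphisms. Let $\cG$ be a complex on $W$ with an action of $G_E$. Suppose that $E_\nu$ occurs in $H^i(W,\cG)$. Then $E_\nu$ occurs in
\[
H^{i'}(W_b,\iota^!\cG[2l])
\]
for some closed fibre $\iota\colon W_b\to W$ of some $W_\alpha\to B_\alpha$, some $l\le\dim B_\alpha$ and some $i'\le i$. If $\cG$ is a sheaf, we can also require $\iota^!\cG[2l]\in D^{\ge0}$.
\end{lem}

\begin{proof}
By \cite[Th.\ finitude, 1.9 and 2.13]{Del77}, we can stratify each $B_\alpha$ into smooth pieces with the following properties. Over each piece the $!$-restriction of $\cG$ is universally locally acyclic, and its direct image commutes with base change. If the piece has dimension $l$, the ordinary restriction of this complex to $W_b$ is $\iota^!\cG[2l]$. Now use the spectral sequence of local cohomology and the Leray spectral sequence. The last assertion holds because $!$-restriction is left exact.
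\end{proof}

In each application, a stratum singles out part of a divisor and records its multiplicities. We order the strata first by the degree of that part and then by its number of points. This gives a filtration by closed subsets.

\begin{lem}\label{lem:cut}
Let $Z$ be a slice and $\cM$ a Kummer sheaf on $Z$. If $E_\nu$ occurs in $H^i(U_Z,\cH_Z\otimes\cM)$, then $\df_{Qn_Z}(\nu)\le\kappa i$.
\end{lem}

\begin{proof}
We use induction on $i$, for all $Z$ and $\cM$ at once. By Proposition \ref{prop:uncut}, we may suppose that $E_\nu$ occurs in $H^{i+1}$ with support in $Z\setminus U_Z$. Stratify this closed set by the multiplicities that are at least four. Suppose that there are $b$ of them, with sum $m\ge4b\ge4$. Map the stratum to the $b$-dimensional space of positions of these zeros. Each fibre is $U_{Z'}$ for a slice $Z'$ with $n_{Z'}=n_Z-m$.

Corollary \ref{cor:costalk} gives $\iota^!\cH_Z=\cK\otimes\cH_{Z'}$. The constant sheaf is a summand of $\cH_{Z'}$, so $\cK$ is a summand of $\iota^!\cH_Z\in{}^pD^{\ge n_Z}$. Since $\cK$ has lisse cohomology sheaves, $\cK\in D^{\ge m}$.

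By Lemma \ref{lem:devissage}, $E_\nu$ occurs in $H^{i'}(U_{Z'},\cH_{Z'}\otimes\cM')\otimes E_{\nu''}$. Here $\cM'$ is Kummer, the entries of $\nu''$ lie in $[0,Qm]$, and
\[
i'\le i+1+2b-m\le i-m/4.
\]
By induction and \eqref{eq:subadd}, the defect is at most $\kappa(i-m/4)+Qm\le\kappa i$.
\end{proof}

\begin{lem}\label{lem:active}
The conclusion of Lemma \ref{lem:cut} also holds for $H^i(U_Z,\cA_Z\otimes\cM)$.
\end{lem}

\begin{proof}
The representation occurs in $H^{i-k}(U_Z,\gr_e\cH^k(\cA_Z)\otimes\cM)$ for some $k\ge0$ and $e$. There are at most $k$ active points, so $e\le3k$. Let $W$ be the space of all pairs $(D_1,D_2)$ with $\deg D_1=e$ and $D_1+D_2\in U_Z$. It is finite over $U_Z$. By \eqref{eq:gr}, our group is $H^{i-k}(W,\cG)$, where $\cG$ is the extension by zero of $\cG_{e,k}\otimes\cM$.

Write $D_1=\sum e_v[v]$, and let $\sum m_v[v]$ be the part of $D_1+D_2$ on the support of $D_1$. Its degree $m$ is at most $3e\le9k$. Stratify $W$ by the multiset of pairs $(e_v,m_v)$, and map each stratum to the space of positions of the points $v$. A fibre is $U_{Z'}$ for a slice with $n_{Z'}=n_Z-m$.

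Over the henselization of $Z$ along $Z'$, the finite map from $W$ splits according to the degrees of the parts of $D_1$ near the various $v$. Consider the piece with degrees $e_v$. Its inverse image of $U_{Z'}$ is exactly our fibre. The direct image of $\cG$ from this piece is the degree-$k$ part of
\[
\bigotimes_v\gr_{e_v}\cH^*(\cA_v)\otimes\cH^0(\cA_{Z'})\otimes\cM.
\]
By base change and Corollary \ref{cor:costalk}, $\iota^!\cG=\cK\otimes\cH_{Z'}\otimes\cM$ with $\cK$ as described there. In Lemma \ref{lem:devissage} we may require $\cK[2l]\in D^{\ge0}$. Lemma \ref{lem:cut} and \eqref{eq:subadd} now bound the defect by $\kappa(i-k)+9kQ\le\kappa i$.
\end{proof}

\begin{thm}\label{thm:vanishing}
If $H^i(T,V_\nu)\ne0$, then $\df_N(\nu)\le\kappa(i+2)$.
\end{thm}

\begin{proof}
The defect is at most $N\le Q(n+1)$, so we may suppose that $i\le n$. By Lemma \ref{lem:lefschetz}, $E_\nu$ occurs in the cohomology of $\cA$ on $L^\times$ in a degree at most $i$.

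Stratify $L^\times$ by $\deg h$, by $\operatorname{ord}_0h$, and by the multiplicities at least four among the other zeros of $h$. If there are $b$ such zeros, map the stratum to the space of their positions and of the leading coefficient of $h$. This space has dimension $b+1$. Each fibre is $U_Z$ for a slice with $m:=n-n_Z\ge4b$.

Corollary \ref{cor:costalk} gives $\iota^!\cA=\cK\otimes\cA_Z$. As in Lemma \ref{lem:cut}, $\cK$ is a summand of $\iota^!\cA\in{}^pD^{\ge n+1}$, so $\cK\in D^{\ge m+1}$. The weights in $\cK$ have entries at most $N-Qn_Z\le Q(m+1)$. Lemma \ref{lem:devissage} leads to cohomology of $U_Z$ in degree at most
\[
i+2(b+1)-(m+1)\le i+1-m/2.
\]
By Lemma \ref{lem:active} and \eqref{eq:subadd},
\[
\df_N(\nu)\le\kappa(i+1-m/2)+Q(m+1)\le\kappa(i+2).\qedhere
\]
\end{proof}

\section{Moment formulas}

The set $\cF_{d,a}$ consists of the rational points of an affine space. Over $\F$, rescaling $x$ identifies this space with $T$, compatibly with the $V_c$. For a monic polynomial $A$, let $\mathsf p_l(A)$ be the $l$-th power sum of its roots.

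\begin{lem}\label{lem:betti}
Let $r=\sum r_c$. Then $\sum_i\dim H^i_c(T,V_\nu)\le3(rp+2)^{(r+1)N}$.
\end{lem}

\begin{proof}
List the entries of $\nu$ as $\nu_1,\dots,\nu_r$, with corresponding elements $c_i\in\cC$. The sheaf $V_\nu$ is a summand of $\bigotimes_i\bigwedge^{\nu_i}V_{c_i}$. Let $A_i$ run over monic polynomials of degree $\nu_i$ and put $A=\prod A_i^{c_i}$. By the symmetric K\"unneth formula, the compactly supported cohomology of this tensor product is, up to a shift, that of
\[
\cL\Big(\mathsf p_d(A)+\sum_{l=1}^Na_l\mathsf p_l(A)\Big)\quad\text{on }T\times\textstyle\prod_i\mathbb A^{\nu_i}.
\]
Integrating over $T$ leaves $\cL(\mathsf p_d(A))$ on the variety $\mathsf p_1(A)=\dots=\mathsf p_N(A)=0$.

By Newton's identities, this variety is defined by the vanishing of at most $N$ coefficients of $A$. On it, $\mathsf p_d(A)$ is a constant multiple of a coefficient of $A$. All these coefficients have degree at most $rp$ in at most $rN$ variables. For $n'$ variables, $m'$ equations and a phase, all of degree at most $e$, Katz's bound \cite[Theorem 12]{Kat01} for the sum of the Betti numbers is $3(e+2)^{n'+m'}$.
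\end{proof}

The next statement contains Theorem \ref{thm:main} as the case $t=0$. Put $\Phi_S=z_S^ND(\mathbf z^S;\mathbf c^S)$, and let $\zeta$ be as in Lemma \ref{lem:det}.

\begin{thm}\label{thm:moments}
There are $q_0,\delta>0$, depending only on $p$ and $r$, such that for $q\ge q_0$, $t\in\{0,\dots,p-1\}$ and $|z_i|=1$,
\[
\frac1{|\cF_{d,a}|}\sum_{f\in\cF_{d,a}}\zeta(f)^t\prod_{i=1}^r\Lambda(z_i,c_if)
=\sum_{S:\ t+\sum_{i\in S}c_i=0}\varepsilon_S\Phi_S+O_{q,r}(q^{-\delta d}).
\]
\end{thm}

\begin{proof}
By \eqref{eq:fe} and Lemma \ref{lem:det}, the assertion is unchanged if we replace $(z_i,c_i,t)$ by $(1/z_i,-c_i,t+c_i)$ for one index $i$. So we may suppose that all $c_i$ lie in $\cC$. Put $I_c=\{i\mid c_i=c\}$ and $r_c=|I_c|$. Call the sets $S$ in the sum \emph{admissible}. We may suppose that $N$ is large.

Let $\Delta(\mathbf z)$ be the product of the Vandermonde determinants of the blocks $I_c$. Let $\rho$ be the weight $(r_c-1,\dots,0)_c$, and let $M(\mathbf z)$ be the left side of the formula. By \eqref{eq:D0}, $\Delta\Phi_S$ is $z_S^ND_0(\mathbf z^S;\mathbf c^S)$ times a Laurent polynomial independent of $N$.

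For a dominant weight $\nu\in\mathbb Z^r$, let $m_\nu$ and $m_{\nu,S}$ be the coefficients of $\mathbf z^{\nu+\rho}$ in $\Delta M$ and in $\varepsilon_S\Delta\Phi_S$. Cauchy's estimate gives
\begin{equation}\label{eq:tail}
m_{\nu,S}\ll q^{-\|\nu-N\mathbf 1_S\|_\infty/8}.
\end{equation}
Both $\Delta M$ and $\sum_S\varepsilon_S\Delta\Phi_S$ are alternating in each block. So the poles cancel, and Weyl's character formula gives
\begin{equation}\label{eq:difference}
M-\sum_S\varepsilon_S\Phi_S=\sum_\nu\Big(m_\nu-\sum_Sm_{\nu,S}\Big)\chi_\nu(\mathbf z).
\end{equation}
Here $\chi_\nu$ is the character of $G_E$ of highest weight $\nu$, and $|\chi_\nu(\mathbf z)|\ll(1+\|\nu\|_\infty)^{r^2}$. Put $\theta=1/(4r)$.

\textbf{Short weights.} Suppose that $\|\nu-N\mathbf 1_S\|_\infty\le\theta N$ for an admissible $S$, which is then unique. By \eqref{eq:fe} and admissibility,
\[
\zeta(f)^t\prod_i\Lambda(z_i,c_if)=\varepsilon_Sz_S^N\prod_i\Lambda(z_i^S,c_i^Sf).
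\]
Expand the last product as a sum over monic $A_1,\dots,A_r$. Only tuples with $\sum\deg A_i\le r(\theta N+r)\le N$ contribute to $m_\nu$.

For such a tuple put $A=\prod A_i^{c_i^S}$, with exponents taken in $\{1,\dots,p-1\}$. The mean over $f$ of the corresponding character vanishes unless $\mathsf p_1(A)=\dots=\mathsf p_N(A)=0$. Since $A$ has at most $N$ distinct roots, Vandermonde's determinant shows that this happens exactly when all nonzero roots have multiplicity divisible by $p$. In that case the mean is $1$. These are exactly the tuples counted by the Euler product $D(\mathbf z^S;\mathbf c^S)$. Hence $m_\nu=m_{\nu,S}$.

\textbf{Long weights.} Suppose that $\|\nu-N\mathbf 1_S\|_\infty>\theta N$ for all admissible $S$. If some entry of $\nu$ lies outside $[0,N]$, then $m_\nu=0$. Otherwise, enlarge $r_1$ by $t$, and let $\tilde\nu$ be obtained by putting $t$ entries $N$ in front of $\nu^1$. Then $\df_N(\tilde\nu)>\theta N$.

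By \eqref{eq:howe} and Lemma \ref{lem:det}, $m_\nu$ is a constant of absolute value one times the mean trace of Frobenius on $V_{\tilde\nu}$, normalized to weight zero. Apply Theorem \ref{thm:vanishing} with $\psi^{-1}$ in place of $\psi$, and use Poincar\'e duality. We get $H_c^{2N-i}(T,V_{\tilde\nu})=0$ for $i\le\theta N/\kappa-2$, where $\kappa$ is bounded in terms of $p$ and $r$. Deligne's theorem \cite[3.3.1]{Del80} and Lemma \ref{lem:betti} give
\[
|m_\nu|\le3\big((r+p)p+2\big)^{(r+p+1)N}q^{1-\theta N/(2\kappa)}.
\]
For $q$ large in terms of $p$ and $r$, this is $O(q^{-\theta N/(4\kappa)})$.

At most $(N+1)^r$ of the $m_\nu$ are nonzero. The terms $m_{\nu,S}$ that remain in \eqref{eq:difference} all have $\|\nu-N\mathbf 1_S\|_\infty>\theta N$. By \eqref{eq:tail}, they contribute $O(q^{-\theta N/9})$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:absolute}]
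Write $f=f_0+b$ with $f_0\in\cF_{d,a}$ and $b\in\F_q$, and put $\xi=\psi(\tr b)$. Then $L(q^{-1/2},cf)=\Lambda(\xi^c,cf_0)$. Take blocks $I_c$ of size $2k_c$ and put $z_i=\xi^{c_i}$. Choose $S_0$ with $|S_0\cap I_c|=k_c$ for all $c$, and take $t\equiv-\sum ck_c$. By \eqref{eq:fe},
\[
\prod_c|L(q^{-1/2},cf)|^{2k_c}=\varepsilon_{S_0}^{-1}z_{S_0}^{-N}\zeta(f_0)^t\prod_i\Lambda(z_i,c_if_0).
\]

Apply Theorem \ref{thm:moments} and group the sets $S$ by the numbers $j_c=|S\cap I_c|$. Fix a group, and let $S$ consist of the first $j_c$ indices of each block. Expand $D_0(\mathbf z^S;\mathbf c^S)$ in characters of $\prod_c\GL_{j_c}\times\GL_{2k_c-j_c}$. The coefficients $\alpha_\lambda$ decay exponentially. By Weyl's character formula, the sum of the $\Phi_S$ in the group is $\sum_\lambda\alpha_\lambda\chi_{\lambda+N\mathbf 1_S}(\mathbf z)$, where that formula also defines $\chi$ for nondominant weights.

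Our point $\mathbf z$ is central in $G_E$. Weyl's dimension formula therefore evaluates this sum as
\[
z_S^ND_0(\mathbf z^S;\mathbf c^S)\,N^{K'}\prod_c\ \prod_{i\le j_c<l\le2k_c}\frac1{l-i}+O(N^{K'-1}),
\]
where $K'=\sum_cj_c(2k_c-j_c)$. We have $K'<K$ unless $j_c=k_c$ for all $c$. In that case the double product is the product of factorials in the statement. The mean of $D_0(\mathbf z^S;\mathbf c^S)$ over $\xi$ is then $\mathfrak a$. Averaging over $a$ and $b$ finishes the proof.
\end{proof}

\begin{rem}
The threshold $q_0$ depends on $p$, because $L$ has dimension only about $d/Q$. In particular, the theorem says nothing about $q=p$. The ordinary and odd polynomial families of \cite{EP} are not treated here.
\end{rem}

\end{document}
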